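# Nuclearity implies finite canonical entanglement entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the vacuum has finite von Neumann entropy on the Doplicher–Longo canonical type I factor, in any spacetime dimension, under either modular nuclearity or Buchholz–Wichmann nuclearity. This settles a conjecture arising from work of Longo and Xu and stated by Panebianco and Wegener. In particular, the entropy is finite for every conformal net. For completely rational nets satisfying the Cardy bound, we prove that it equals $\frac c3\log\frac1\ell+O(1)$ as the splitting distance $\ell$ tends to zero.

## 1. Introduction

Local algebras in quantum field theory are of type III, so the vacuum has no finite von Neumann entropy on them. For nested regions $O\Subset\tilde O$, however, the split property provides a canonical type I factor $\mathcal A(O)\subset\mathcal F\subset\mathcal A(\tilde O)$ [DL]. Longo and Xu [LX] defined the *canonical entanglement entropy* $S(O,\tilde O)$ as the vacuum entropy of $\mathcal F$. It is the continuum form of the reflected entropy of Dutta and Faulkner [DF]. The conjecture is that nuclearity makes it finite [PW].

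### Previous results

- Longo and Xu [LX] proved finiteness for chiral free fermions.
- Panebianco and Wegener [PW] extended this to certain subnets of free fermions, including the $U(1)$ current and the $SU(n)$ loop group nets.
- General theorems were available for smaller quantities. Modular nuclearity bounds the relative entropy of entanglement [HS], and modular $p$-nuclearity with $p<1$ bounds the mutual information [PW].
- Henriques and Tener [HT] proved that $Z(\beta)=\operatorname{Tr}e^{-\beta L_0}$ is finite for every conformal net and every $\beta>0$. Xu [X26] deduced that the mutual information is finite for every conformal net, and found its short-distance asymptotics in the completely rational case.

Mutual information is only a lower bound for the canonical entropy. To my knowledge, finiteness of the latter was not known for any massive or higher-dimensional model. Its short-distance behaviour was known only from replica and numerical calculations [DF, BC].

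### New results

Let $\mathcal A$ be a net of von Neumann algebras over the double cones of Minkowski space. Assume that the vacuum $\Omega$ is cyclic and separating for each $\mathcal A(O)$. Let $H\ge0$ generate the time translations, with $H\Omega=0$. The two standard nuclearity conditions are as follows.

**(MN)** [BDL90] For all $O\Subset\tilde O$, the map $\mathcal A(O)\ni a\mapsto\Delta_{\tilde O}^{1/4}a\Omega$ is nuclear.

**(EN)** [BW] For each $O$ there are $C_O,q>0$ such that $\mathcal A(O)\ni a\mapsto e^{-\beta H}a\Omega$ has nuclear norm at most $\exp(C_O\beta^{-q})$ for $0<\beta\le1$.

**Theorem A.** *In any dimension, each of* (MN) *and* (EN) *implies $S(O,\tilde O)<\infty$ for all $O\Subset\tilde O$. The same conclusion holds for intervals in every conformal net on the circle.*

Here a conformal net is local and diffeomorphism covariant. Theorem A applies, for example, to the massive free scalar field in four dimensions, which satisfies (EN) [BW].

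Any pair of intervals $O\Subset\tilde O$ is Möbius equivalent to $(-e^{-\ell},e^{-\ell})\subset(-1,1)$ for a unique $\ell>0$. Write $S(\ell)$ for its canonical entropy and $I(\ell)$ for the mutual information of $O$ and $\tilde O'$.

**Theorem B.** *Let $\mathcal A$ be a conformal net of central charge $c$ which satisfies the Cardy bound*
$$\log Z(\beta)\le\frac{\pi^2c}{6\beta}+K\qquad(\beta>0)\tag{C}$$
*for some constant $K$. Then for $0<\ell\le1$,*
$$I(\ell)\le S(\ell)\le\frac c3\log\Big(1+50\,\frac{I(\ell/2)-I(\ell)}{\ell}\Big)+K+1.$$
*If $\mathcal A$ is also completely rational, then as $\ell\to0$,*
$$S(\ell)=\frac c3\log\frac1\ell+O(1),\qquad S(\ell)-I(\ell)=O(1).$$

Condition (C) holds whenever the modular transform of the vacuum character is a finite combination of characters with $L_0\ge0$; see [Z]. So the asymptotic formula covers the $SU(n)$ loop group nets, the even lattice nets, the Virasoro nets with $c<1$ and the Moonshine net.

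### Method

The proof of Theorem A adapts the method Xu used for free fermions in [X18, §3]. One writes a singular operator function as an integral of resolvents, controls the resolvents by an order inequality, and concludes from Schatten summability. We apply this to the square root of a relative modular operator. The order inequality is no longer automatic, and we produce it by a truncation. Theorem B needs a separate argument, which bounds the energy of the canonical purification.

## 2. An abstract formulation

Inner products are linear in the second variable, and $(u,v)=\operatorname{Re}\langle u,v\rangle$. We write $\omega_u$ for the vector functional of $u$, and $\omega=\omega_\Omega$. The letters $C,C_0,C_1$ denote absolute constants.

For a normal positive functional $\rho$, let $\xi_\rho$ be its representative in the natural cone. For faithful $\phi,\psi$, the relative modular operator is defined by $J\Delta_{\phi,\psi}^{1/2}x\xi_\psi=x^*\xi_\phi$. We use the Powers–Størmer inequality
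$$\|\xi_\rho-\xi_\tau\|^2\le\|\rho-\tau\|.\tag{1}$$
For unit vectors $u,v$ in a normal representation, Raggio's inequality [R] states that $|\langle u,v\rangle|^2\le\langle\xi_{\omega_u},\xi_{\omega_v}\rangle$. Equivalently, $\|\xi_{\omega_u}-\xi_{\omega_v}\|\le\sqrt2\operatorname{dist}(u,\mathbb Cv)$. Rescaling $v$, we obtain
$$\|\xi_{\omega_u}-\xi_{\omega_v}\|\le3\|u-v\|\qquad(\|u\|=1,\ v\text{ arbitrary}).\tag{2}$$

The standard Hilbert space of $A\bar\otimes B$ is $L^2(A)\otimes L^2(B)$. For a vector $\zeta$ in it, let $\|\zeta\|_p$ be the $\ell^p$ norm of its Schmidt coefficients. For a normal state $\rho$, let $p_1\ge p_2\ge\cdots$ be the squared Schmidt coefficients of $\xi_\rho$, and put
$$S_R(\rho)=-\sum_kp_k\log p_k.$$

For a standard split inclusion $N\subset M$, the standard implementation of $N\vee M'\cong N\bar\otimes M'$ carries $\mathcal F$ to $B(L^2(N))\otimes1$ [DL]. It carries $\Omega$ to $\xi_\rho$, where $\rho(a\otimes b)=\omega(ab)$. Thus the canonical entropy is $S_R(\rho)$. We take this as the definition whenever $\rho$ is normal.

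**Definition.** Let the unit vector $\Omega\in\mathcal H$ be cyclic and separating for both $N$ and $M$, where $N\subset M$. The inclusion has *property $\mathrm N(\nu)$* if there are normal positive functionals $\phi_j$ on $N$ and vectors $\eta_j\in\mathcal H$ such that $\sum_j\phi_j(1)\le\nu$, $\|\eta_j\|\le1$, and
$$\omega(ab)=\sum_j\phi_j(a)\,(\eta_j,b\Omega)\qquad(a\in N,\ b=b^*\in M').\tag{3}$$

Taking $b=1$ shows that $\sum_j\phi_j\ge\omega$ on $N$. So this sum is faithful, and $\nu\ge1$.

The series (3) defines a normal functional on $N\bar\otimes M'$. It is positive on the algebraic tensor product, hence positive. Since $\Omega$ is cyclic, its GNS representation is a normal extension of $a\otimes b\mapsto ab$.

**Theorem C.** *Suppose that each of the three consecutive inclusions in $N_0\subset N_1\subset N_2\subset N_3$ has property $\mathrm N(\nu)$. Then the state $\rho(a\otimes b)=\omega(ab)$ on $N_0\bar\otimes N_3'$ satisfies*
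$$S_R(\rho)\le C\,\nu\log^2(2\nu).$$

We prove this in Sections 3 and 4. The bound is not claimed to be sharp, and it does not give an area law.

**Proof of Theorem A from Theorem C.** Insert two regions between $O$ and $\tilde O$. It then suffices to show that the inclusion $N\subset M$ of any strictly nested pair has property $\mathrm N(\nu)$ for some $\nu$.

Suppose that $\Theta:N\to\mathcal H$ is normal and nuclear, that $R$ is a real-linear contraction of $\mathcal H$, and that
$$\omega(ab)=(\Theta(a),Rb\Omega)\qquad(a\in N_{sa},\ b\in M'_{sa}).\tag{4}$$
Write $\Theta=\sum f_j(\cdot)v_j$ with $\|v_j\|=1$ and $\sum\|f_j\|<\infty$. Since $\Theta$ is normal, we may replace each $f_j$ by its normal part. Decompose each $f_j$ into four positive functionals, absorb the phases into the vectors, and apply the real transpose of $R$ to those vectors. This gives (3). It remains to verify (4).

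*Under (MN).* Take $\Theta(a)=\Delta_M^{1/4}a\Omega$ and $Rb\Omega=\Delta_M^{-1/4}b\Omega$, extended by zero on the real orthogonal complement. For self-adjoint $b\in M'$,
$$\|\Delta_M^{-1/4}b\Omega\|^2\le\|b\Omega\|\,\|\Delta_M^{-1/2}b\Omega\|=\|b\Omega\|^2,$$
so $R$ is a contraction.

*Under (EN).* We follow [BDF]. Choose $\delta>0$ with $e^{itH}Ne^{-itH}\subset M$ for $|t|<\delta$. For such $t$ and self-adjoint $a,b$, the number $\langle b\Omega,e^{itH}a\Omega\rangle$ is real. Hence $(\sin(tH)a\Omega,b\Omega)=0$.

Fix $\kappa\in(\frac q{q+1},1)$. Choose a real even $g\in C_c^\infty(-\delta,\delta)$ with $g(0)=1$, from a suitable Gevrey class, so that
$$f(E):=1-\frac1\pi\int g(t)\frac{\sin tE}{t}\,dt=2\int_E^\infty\hat g=O(e^{-E^\kappa}).$$
Here $\hat g(E)=\frac1{2\pi}\int g(t)e^{-itE}dt$. The integrals over $|t|>\epsilon$ converge pointwise and boundedly in $E$ as $\epsilon\to0$. So (4) holds with $\Theta(a)=f(H)a\Omega$ and $R=1$.

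Apply (EN) with $\beta=k^{-1/(q+1)}$. The nuclear norm of $1_{[k-1,k)}(H)\Theta$ is then at most a constant times
$$\exp\big(-(k-1)^\kappa+(1+C_O)k^{q/(q+1)}\big).$$
This is summable in $k$, so $\Theta$ is nuclear.

*Conformal nets.* The trace class condition holds by [HT, Theorem B], and it implies (MN) by [BDL07]. ∎

## 3. The resolvent estimate

The first step shows that square roots of dominated functionals of small tensor rank have good approximations in a Schatten norm. The use of Chebyshev polynomials to limit entanglement is borrowed from [AKLV].

**Proposition 1.** *Let $\phi,\psi$ be faithful normal positive functionals on $A,B$, and let $\sigma=\phi\otimes\psi$. Let $\tau=\sum_{m=1}^r\alpha_m\otimes\gamma_m$, where $\alpha_m,\gamma_m$ are hermitian, $\pm\alpha_m\le\phi$ and $\pm\gamma_m\le\psi$. Suppose that*
$$n^{-2}\sigma\le\tau\le\sigma$$
*for some real $n\ge2$. Then there is a vector $\zeta$ with*
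$$\|\xi_\tau-\zeta\|\le\frac2n\|\xi_\sigma\|,\qquad\|\zeta\|_{4/3}\le(2r)^{Cn\log n}\|\xi_\sigma\|.$$

**Proof.** Put $\xi=\xi_\sigma=\xi_\phi\otimes\xi_\psi$ and $\Delta=\Delta_\phi\otimes\Delta_\psi$.

*Step 1: the resolvent integral.* By the commutant Radon–Nikodym theorem, there are self-adjoint contractions $x_m\in A$ and $y_m\in B$ such that $X=\sum x_m\otimes y_m$ satisfies
$$\tau(x)=\langle\xi,xJXJ\xi\rangle.$$
The order hypothesis gives $n^{-2}\le X\le1$.

Let $D=\Delta_{\tau,\sigma}$. For $x\in A\bar\otimes B$,
$$\|D^{1/2}x\xi\|^2=\tau(xx^*)=\|X^{1/2}\Delta^{1/2}x\xi\|^2.$$
The vectors $x\xi$ form a core for both closed forms, so $D=\Delta^{1/2}X\Delta^{1/2}$. In particular $D\xi=JX\xi$, and so $\|D\xi\|\le\|\xi\|$.

For $t>0$ define
$$u_t=\Big(\frac{\Delta}{t+\Delta}\Big)^{1/2},\qquad v_t=\Big(\frac t{t+\Delta}\Big)^{1/2},\qquad Y_t=v_t^2+u_tXu_t.$$
Then $n^{-2}\le Y_t\le1$, and $t+D=(t+\Delta)^{1/2}Y_t(t+\Delta)^{1/2}$ as closed forms. Hence $t(t+D)^{-1}=v_tY_t^{-1}v_t$. Since $\xi_\tau=D^{1/2}\xi$,
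$$\xi_\tau=\frac1\pi\int_0^\infty\frac{D}{t+D}\,\xi\,\frac{dt}{\sqrt t}=\frac1\pi\int_0^\infty\big(\xi-v_tY_t^{-1}v_t\xi\big)\frac{dt}{\sqrt t}.\tag{5}$$
Because $\|D(t+D)^{-1}\xi\|\le\|\xi\|/t$, the part with $t>n^2$ has norm at most $\frac{2}{\pi n}\|\xi\|$.

*Step 2: polynomial approximation.* Put $\epsilon=n^{-2}$ and $k=\lceil2n\log n\rceil$. With $\mathsf T_k$ the Chebyshev polynomial, define a polynomial $Q$ by
$$1-yQ(y)=\mathsf T_k\Big(\frac{1+\epsilon-2y}{1-\epsilon}\Big)\Big/\mathsf T_k\Big(\frac{1+\epsilon}{1-\epsilon}\Big).$$
The denominator is at least $\frac12(\frac{n+1}{n-1})^k\ge\frac12n^4$. Thus $|Q(y)-y^{-1}|\le2n^{-2}$ on $[\epsilon,1]$.

The linear polynomial inside the numerator has coefficients of total absolute value at most $5$. By the Chebyshev recursion, those of $Q$ have total absolute value at most $11^k$.

Set
$$\zeta=\frac1\pi\int_0^{n^2}\big(\xi-v_tQ(Y_t)v_t\xi\big)\frac{dt}{\sqrt t}.$$
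By (5), $\|\xi_\tau-\zeta\|\le(\frac2{\pi n}+\frac4{\pi n})\|\xi\|\le\frac2n\|\xi\|$.

*Step 3: the Schatten norm.* We claim that $F(\Delta)$ has norm at most $C_0$ with respect to $\|\cdot\|_{4/3}$, for every continuous monotone $F:(0,\infty)\to[0,1]$.

Identify vectors with Hilbert–Schmidt operators. Suppose first that $\Delta_\phi$ and $\Delta_\psi$ have finite spectrum. Then each projection $1_{(s,\infty)}(\Delta)$ is a block triangular truncation. Such truncations are uniformly bounded on the Schatten class $S_{4/3}$ [GK, Ch. III]. For increasing $F$, the operator $F(\Delta)$ is a convex combination of these projections, including $0$ and $1$. For decreasing $F$, use $1-F$.

In general, approximate $\log\Delta_\phi$ and $\log\Delta_\psi$ by simple functions of themselves. The resulting operators converge strongly to $F(\Delta)$. The claim follows because $\|\cdot\|_{4/3}$ is lower semicontinuous.

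With respect to $\|\cdot\|_{4/3}$, the operator $X$ has norm at most $r$, so $Y_t$ has norm at most $2C_0^2r$. Also $\|\xi\|_{4/3}=\|\xi\|$, since $\xi$ is a product vector. Therefore
$$\|\zeta\|_{4/3}\le n\big(1+C_0^2(22C_0^2r)^k\big)\|\xi\|.\qquad∎$$

## 4. Truncation and proof of Theorem C

The next lemma lets us replace the vacuum by a nearby functional to which Proposition 1 applies. The construction is related to the smoothing of Datta and Renner [DR]. Write $\mathcal K_N=\overline{N'_{sa}\Omega}$, regarded as a real Hilbert space.

**Lemma 2.** *Let $N\subset M$ have property $\mathrm N(\nu)$, and let $\varepsilon>0$. There is a contraction $w\in N'$ with $\|w\Omega-\Omega\|\le\varepsilon$ such that*
$$G:\mathcal K_M\to\mathcal K_N,\qquad Gb\Omega=w^*bw\,\Omega,$$
*is a contraction of Hilbert–Schmidt norm at most $\nu/\varepsilon$.*

**Proof.** Put $\phi=\sum\phi_j$ and $\lambda=\nu/\varepsilon^2$. Let $\Psi$ represent $\omega+\lambda^{-1}\phi$ in the natural cone of $(N,\Omega)$. The formula $wa\Psi=a\Omega$, for $a\in N$, defines a contraction $w\in N'$. By (1),
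$$\|w\Omega-\Omega\|=\|w(\Omega-\Psi)\|\le\varepsilon.$$

Put $d=JwJ\in N$. Then $d\Psi=\Omega$, and $w\Omega=wd\Psi=d\Omega$. For $b\in M'_{sa}$ we get $\|w^*bw\Omega\|\le\|db\Omega\|\le\|b\Omega\|$. So $G$ is a contraction.

The identity $d\Psi=\Omega$ also gives $\phi(d^*\cdot d)\le\lambda\omega$ on $N$. Hence there are positive $z_j\in N'$ with
$$\phi_j(d^*ad)=\omega(az_j),\qquad\sum_jz_j\le\lambda,\qquad\sum_j\omega(z_j)\le\nu.$$
Fix $b\in M'_{sa}$ and put $t_j=(\eta_j,b\Omega)$. By (3), for every $a\in N$,
$$\omega(a\,w^*bw)=\omega(d^*ad\,b)=\sum_jt_j\,\omega(az_j).$$
Since $\Omega$ is cyclic for $N$, it follows that $w^*bw=\sum t_jz_j$. The Kadison–Schwarz inequality gives $(\sum t_jz_j)^2\le\lambda\sum t_j^2z_j$. Thus
$$\|Gb\Omega\|^2\le\lambda\sum_j\omega(z_j)\,(\eta_j,b\Omega)^2.$$
This extends by continuity to $\mathcal K_M$. Summing over a real orthonormal basis gives $\|G\|_{HS}^2\le\lambda\nu=\nu^2/\varepsilon^2$. ∎

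**Proof of Theorem C.** Fix a real number $n\ge2\nu$, and put
$$\varepsilon=(\nu/n)^{2/3},\qquad\Lambda=\nu/\varepsilon\le n.$$

*Step 1: truncation.* Apply Lemma 2 to $N_1\subset N_2$ and to $N_2\subset N_3$. This gives $w_1\in N_1'$ and $w_2\in N_2'$, with maps $G_1$ and $G_2$. Let $\rho'$ be the functional on $N_0\bar\otimes N_3'$ given by the vector $w_2w_1\Omega$. This vector is within $2\varepsilon$ of $\Omega$, so (2) gives
$$\|\xi_\rho-\xi_{\rho'}\|\le6\varepsilon.\tag{6}$$

Let $\phi_j,\eta_j$ be the data in (3) for $N_0\subset N_1$. Put $\phi=\sum\phi_j$ and $G=G_1G_2$. For $a\in N_0$ and self-adjoint $b\in N_3'$,
$$\rho'(a\otimes b)=\omega(a\,w_1^*w_2^*bw_2w_1)=\sum_j\phi_j(a)\,(\eta_j,Gb\Omega).\tag{7}$$
The contraction $G$ is a product of two Hilbert–Schmidt operators. So it has a real singular value decomposition
$$G=\sum_ms_m\,e_m\,(f_m,\cdot),\qquad1\ge s_1\ge s_2\ge\cdots,\qquad\sum_ms_m\le\Lambda^2.$$

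*Step 2: domination.* On $N_3'$ define
$$\gamma=\sum_ms_m\omega_{f_m},\qquad\psi=\tfrac12\big(\Lambda\omega+\Lambda^{-1}\gamma\big).$$
Then $\sigma=\phi\otimes\psi$ is faithful, and
$$\sigma(1)\le\nu\Lambda=\varepsilon^2n^2.\tag{8}$$
Let $G_{>r}$ be the part of $G$ with $m>r$. For $b\ge0$ we have $(f_m,b\Omega)^2\le\omega(b)\omega_{f_m}(b)$. Therefore
$$\|G_{>r}b\Omega\|^2\le s_{r+1}\,\omega(b)\gamma(b)\le s_{r+1}\psi(b)^2\qquad(r\ge0).\tag{9}$$

Define hermitian functionals by $\alpha_m=\sum_j(\eta_j,e_m)\phi_j$ and, for $b=b^*$, by $\gamma_m(b)=s_m(f_m,b\Omega)$. Then $\pm\alpha_m\le\phi$, and $\pm\gamma_m\le\psi$ by (9) with $r=0$.

By (7), the difference $\rho'-\sum_{m\le r}\alpha_m\otimes\gamma_m$ equals $\sum_j\phi_j\otimes\chi_j$, where $\chi_j(b)=(\eta_j,G_{>r}b\Omega)$. Each $\phi_j$ is positive, and $\pm\chi_j\le\sqrt{s_{r+1}}\,\psi$ by (9). Hence
$$\pm\Big(\rho'-\sum_{m\le r}\alpha_m\otimes\gamma_m\Big)\le\sqrt{s_{r+1}}\;\sigma.$$
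Taking $r=0$ gives $\rho'\le\sigma$.

Now take $r=\lceil n^6\rceil$, so that $s_{r+1}\le\Lambda^2/r\le n^{-4}$. Set
$$\tau=\sum_{m\le r}\alpha_m\otimes\gamma_m+2n^{-2}\sigma.$$
Then $n^{-2}\sigma\le\tau-\rho'\le3n^{-2}\sigma$. By (1) and (8),
$$\|\xi_{\rho'}-\xi_\tau\|\le\sqrt3\,\varepsilon.\tag{10}$$

*Step 3: the Schmidt tail.* We have $(2n)^{-2}\sigma\le\tau/4\le\sigma$. Apply Proposition 1 to $\tau/4$, with parameters $2n$ and $r+1$, and double the resulting vector. Together with (6), (8) and (10), this yields $\zeta$ with
$$\|\xi_\rho-\zeta\|\le10\varepsilon,\qquad\|\zeta\|_{4/3}\le e^{Cn\log^2n}.$$
Keeping only the $m$ largest Schmidt terms of $\zeta$ changes it by at most $m^{-1/4}\|\zeta\|_{4/3}$. Since $\varepsilon\ge1/n$, the vector $\xi_\rho$ is therefore within $11\varepsilon$ of a vector of Schmidt rank at most $e^{C_1n\log^2n}$. By the Eckart–Young theorem,
$$\sum_{k:\ \log k>C_1n\log^2n}p_k\le121\,(\nu/n)^{4/3}\qquad(n\ge2\nu).$$

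*Step 4: the entropy.* Use this estimate with $n_i=2^i\nu$ for $i\ge1$. Since $4/3>1$,
$$\sum_kp_k\log k\le C_1n_1\log^2n_1+121\,C_1\sum_{i\ge1}2^{-4i/3}\,n_{i+1}\log^2n_{i+1}\le C\nu\log^2(2\nu).$$
Positivity of relative entropy with respect to the distribution $6/(\pi k)^2$ gives
$$S_R(\rho)\le2\sum_kp_k\log k+\log(\pi^2/6).\qquad∎$$

## 5. Proof of Theorem B

Let $\mathcal A$ be a conformal net on $\mathcal H$. Let $O=(-1,1)$, which is a half circle, and put $M=\mathcal A(O)$, so that $M'=\mathcal A(O')$. Let $U_s$ implement $x\mapsto e^{-s}x$. By [BDL07, §2],
$$\Delta_M^{1/4}U_sa\Omega=e^{-sL_0}\Delta_M^{1/4}a\Omega\qquad(a\in M,\ s\ge0).\tag{11}$$

On $\mathcal M=M\bar\otimes M'$, acting standardly on $\mathcal H\otimes\mathcal H$, put
$$\theta_s=\operatorname{Ad}U_s\otimes\mathrm{id},\qquad\sigma=\omega\otimes\omega,\qquad\rho_\ell(a\otimes b)=\omega(U_\ell aU_\ell^*\,b).$$
The states $\rho_\ell$ are normal and faithful, by the split and Reeh–Schlieder properties. We have $\sigma\theta_s=\sigma$ and $\rho_\ell\theta_s=\rho_{\ell+s}$. Moreover $S(\ell)=S_R(\rho_\ell)$, and $I(\ell)$ is the relative entropy of $\rho_\ell$ with respect to $\sigma$. The function $I$ is nonincreasing, and it is finite by [X26, Theorem 1.1].

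Write $\xi_\ell=\xi_{\rho_\ell}$ and $\mathsf L=L_0\otimes1$, and define the energy
$$E(\ell)=\|\mathsf L^{1/2}\xi_\ell\|^2\in[0,\infty].$$

### 5.1 The energy of the canonical purification

We recall a standard construction. For faithful normal states $\phi,\psi$ on $\mathcal M$, let $V$ be the isometry $x\xi_{\psi\theta_s}\mapsto\theta_s(x)\xi_\psi$. It satisfies $\|\Delta_{\phi,\psi}^{1/2}V\eta\|=\|\Delta_{\phi\theta_s,\psi\theta_s}^{1/2}\eta\|$ on the domain of the right side. By interpolation,
$$\Gamma_{\phi,\psi}(z)=\overline{\Delta_{\phi,\psi}^{z}\,V\,\Delta_{\phi\theta_s,\psi\theta_s}^{-z}}$$
is a holomorphic family of contractions on the strip $0<\operatorname{Re}z<\frac12$.

The operator $\Gamma_{\phi,\phi}(\frac14)$ sends $\Delta_{\phi\theta_s}^{1/4}x\xi_{\phi\theta_s}$ to $\Delta_\phi^{1/4}\theta_s(x)\xi_\phi$. It therefore preserves the natural cone. Applying this to $M_2(\mathcal M)$ with the functional $\phi_1\oplus\phi_2$ gives:

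**(P)** The map on $M_2(L^2(\mathcal M))$ that acts by $\Gamma_{\phi_i,\phi_j}(\frac14)$ on the $(i,j)$ entry preserves the natural cone.

By (11), $\Gamma_{\sigma,\sigma}(\frac14)=e^{-s\mathsf L}$.

Part (a) of the next lemma is in the spirit of the relation between energy and entropy derivatives in [CF]. Part (b) uses the contraction property of noncommutative Dirichlet forms [Ci].

**Lemma 3.** *For every conformal net:*

*(a) $E(\ell)\le\frac2\pi|I'(\ell)|$ wherever $I$ is differentiable;*

*(b) $E(\ell+s)\le2e^sE(\ell)$ for $s>0$.*

**Proof.** Write $\xi=\xi_\ell$ and $\xi'=\xi_{\ell+s}$.

(a) Put $A=\Delta_{\sigma,\rho_\ell}$, $B=\Delta_{\sigma,\rho_{\ell+s}}$, $\Gamma=\Gamma_{\sigma,\rho_\ell}$ and $\delta=I(\ell)-I(\ell+s)$. Then $V\xi'=\xi$ and $\Gamma(x)B^x\xi'=A^x\xi$ for $0<x<\frac12$.

By Araki's definition of relative entropy and dominated convergence,
$$\langle\xi,A^x\xi\rangle=1-xI(\ell)+o(x)\qquad(x\downarrow0).$$
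It follows that $\|A^x\xi-\xi\|^2=o(x)$. The same statements hold for $B$, $\xi'$ and $I(\ell+s)$.

The quadratic form $q_x(\eta)=\|\eta\|^2-(V\eta,\Gamma(x)\eta)$ satisfies $0\le q_x(\eta)\le2\|\eta\|^2$. We compute
$$q_x(B^x\xi')=\tfrac12\big(\|B^x\xi'\|^2-\|A^x\xi\|^2+\|VB^x\xi'-A^x\xi\|^2\big)=x\delta+o(x).$$
The triangle inequality for $q_x^{1/2}$ then gives $q_x(\xi')=x\delta+o(x)$.

The function $h(z)=1-(\xi,\Gamma(z)\xi')$ is nonnegative and harmonic on the strip, and $h(x)=q_x(\xi')$. The map $z\mapsto\tan\pi z$ takes the strip conformally onto the right half-plane and sends $\frac14$ to $1$. Harnack's inequality therefore gives $h(\frac14)\le h(x)/\tan\pi x$ for $0<x<\frac14$. Letting $x\to0$, we obtain
$$h(\tfrac14)\le\delta/\pi.$$

Now use (P) with $(\phi_1,\phi_2)=(\sigma,\rho_\ell)$. Apply the map to the cone element $\left(\begin{smallmatrix}\xi'&\xi'\\\xi'&\xi'\end{smallmatrix}\right)$ and pair the result with the cone element $\left(\begin{smallmatrix}\xi&-\xi\\-\xi&\xi\end{smallmatrix}\right)$. Self-duality of the cone gives
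$$\langle\xi,e^{-s\mathsf L}\xi'\rangle-2\big(\xi,\Gamma(\tfrac14)\xi'\big)+1\ge0.$$
Thus $1-\|e^{-s\mathsf L}\xi\|\le2h(\frac14)\le2\delta/\pi$, and so $\langle\xi,(1-e^{-2s\mathsf L})\xi\rangle\le4\delta/\pi$. Divide by $2s$ and let $s\downarrow0$.

(b) The vector $\eta=(U_s^*\otimes1)\xi$ represents $\rho_{\ell+s}$. So $\eta=\xi'u$ for a partial isometry $u\in\mathcal M$, in bimodule notation. Put $\xi''=u^*\xi'u$. Both matrices
$$W_\pm=\begin{pmatrix}\xi'&\pm\eta\\\pm J\eta&\xi''\end{pmatrix}$$
lie in the natural cone. Use (P) for $\theta_t$ with $\phi_1=\phi_2=\sigma$, and pair the image of $W_+$ with $W_-$. This gives
$$2\langle\eta,e^{-t\mathsf L}\eta\rangle\le\langle\xi',e^{-t\mathsf L}\xi'\rangle+\langle\xi'',e^{-t\mathsf L}\xi''\rangle\le\langle\xi',e^{-t\mathsf L}\xi'\rangle+1.$$
Subtract from $2$, divide by $t$ and let $t\downarrow0$. We get $E(\ell+s)\le2\|\mathsf L^{1/2}\eta\|^2$.

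Finally, $2L_0$ is the sum of the positive generators of translations and special conformal transformations. Dilations scale these by $e^{\pm s}$. Hence $U_sL_0U_s^*\le e^sL_0$, which proves (b). ∎

For almost every $u\in(\ell/2,\ell)$, Lemma 3 gives $E(\ell)\le\frac4\pi e^{\ell/2}|I'(u)|$. Averaging over $u$ and using monotonicity of $I$, we obtain
$$E(\ell)\le5\,\frac{I(\ell/2)-I(\ell)}{\ell}\qquad(0<\ell\le1).\tag{12}$$

### 5.2 From energy to entropy

For smooth real $f$ on $\mathbb R/2\pi\mathbb Z$, let $\langle f\rangle$ be its mean. Let $T(f)=\sum\hat f_nL_n$ be the smeared stress tensor, so that $T(1)=L_0$. We use three standard facts [CW, FH].

1. The linear energy bound gives $|T(f)|\le C_f(1+L_0)$. So in a state of finite energy, the expectation of $T(f)$ is finite and linear in $f$.
2. $T(f)$ has vacuum expectation zero. It is affiliated with the algebra of any interval containing the support of $f$.
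3. If $f>0$ and $\beta=\langle1/f\rangle^{-1}$, then $T(f)$ is unitarily equivalent to
$$\beta\Big(L_0-\frac c{24}\Big)+\frac c{24}\Big\langle f-\frac{f'^2}{f}\Big\rangle.$$
This is the Schwarzian transformation law for the diffeomorphism with derivative $\beta/f$.

**Lemma 4.** *Assume* (C). *Let $\varrho$ be a density matrix on $\mathcal H$ which agrees with the vacuum on $M$ and on $M'$. If $E=\operatorname{Tr}\varrho L_0<\infty$, then*
$$-\operatorname{Tr}\varrho\log\varrho\le\frac c3\log(1+\pi^2E)+K+1.$$

**Proof.** If $E=0$, then $\varrho$ is the vacuum and there is nothing to prove, since $K\ge0$. Otherwise put $\lambda=1/E$.

Let $f>0$ be smooth and equal to $\lambda$ near both endpoints of $O$. Then $f=\lambda+h_1+h_2$, with $h_1$ supported in $O$ and $h_2$ in $O'$. Each $T(h_i)$ has the same distribution in $\varrho$ as in the vacuum. So the expectation of $T(f)$ in $\varrho$ is $\lambda E=1$.

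Combine the Gibbs variational principle, fact 3, the inequality $\beta\le\langle f\rangle$ and (C). This gives
$$-\operatorname{Tr}\varrho\log\varrho\le1+\log\operatorname{Tr}e^{-T(f)}\le1+K+\frac c{24}\Big\langle\frac{4\pi^2+f'^2}{f}\Big\rangle.$$
Choose such functions $f$ with $|f'|\le2\pi$, converging uniformly to
$$f_0(\vartheta)=\lambda+2\pi\operatorname{dist}(\vartheta,\partial O).$$
Since $\langle1/f_0\rangle=\pi^{-2}\log(1+\pi^2/\lambda)$, the last term has upper limit at most $\frac c3\log(1+\pi^2E)$. ∎

### 5.3 Conclusion

*Upper bound.* Let $\varrho$ be the reduced density matrix of $\xi_\ell$ on the first factor of $\mathcal H\otimes\mathcal H$. Its entropy is $S(\ell)$ and its energy is $E(\ell)$. It agrees with $\omega$ on $M$ by the definition of $\rho_\ell$. It also agrees with $\omega$ on $M'=JMJ$, because $(J\otimes J)\xi_\ell=\xi_\ell$. Lemma 4 and (12) now give the upper bound, since $5\pi^2<50$.

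*Lower bound.* We adapt the finite-dimensional argument of [DF]. Let $P\subset M$ be a unital full matrix subalgebra, and put $\bar P=JPJ$. Let both act on the first factor, and put $F=1\otimes B(\mathcal H)$. In the state $\xi_\ell$, the entropy of $F$ is $S(\ell)<\infty$.

Weak monotonicity of entropy, written in terms of mutual information, says
$$I(P:F)+I(\bar P:F)\le2S(\ell).$$
The two terms are equal by $J\otimes J$ symmetry. Hence $I(P:1\otimes M')\le I(P:F)\le S(\ell)$. The factor $M$ is hyperfinite, so we may let $P$ increase to $M$. Martingale convergence of relative entropy gives $I(\ell)\le S(\ell)$.

*Asymptotics.* Let $\mathcal A$ be completely rational, with global index $\mu$. The cross ratio of our configuration is $\cosh^{-2}(\ell/2)$. So [X26, §4.1, (17)] reads
$$I(\ell)=\frac c3\log\frac2\ell-\frac12\log\mu+o(1)\qquad(\ell\to0).$$
In particular, $I(\ell/2)-I(\ell)$ stays bounded. Both bounds on $S(\ell)$ are then $\frac c3\log\frac1\ell+O(1)$, which proves Theorem B. ∎

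## References

- [AKLV] I. Arad, A. Kitaev, Z. Landau, U. Vazirani, *An area law and sub-exponential algorithm for 1D systems*, arXiv:1301.1162.
- [BC] P. Bueno, H. Casini, *Reflected entropy, symmetries and free fermions*, JHEP (2020).
- [BDF] D. Buchholz, C. D'Antoni, K. Fredenhagen, *The universal structure of local algebras*, Commun. Math. Phys. 111 (1987).
- [BDL90] D. Buchholz, C. D'Antoni, R. Longo, *Nuclear maps and modular structures I, II*, J. Funct. Anal. 88 (1990); Commun. Math. Phys. 129 (1990).
- [BDL07] D. Buchholz, C. D'Antoni, R. Longo, *Nuclearity and thermal states in conformal field theory*, arXiv:math-ph/0603083.
- [BW] D. Buchholz, E. Wichmann, *Causal independence and the energy-level density of states in local quantum field theory*, Commun. Math. Phys. 106 (1986).
- [CF] F. Ceyhan, T. Faulkner, *Recovering the QNEC from the ANEC*, Commun. Math. Phys. 377 (2020).
- [Ci] F. Cipriani, *Dirichlet forms and Markovian semigroups on standard forms of von Neumann algebras*, J. Funct. Anal. 147 (1997).
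- [CW] S. Carpi, M. Weiner, *On the uniqueness of diffeomorphism symmetry in conformal field theory*, Commun. Math. Phys. 258 (2005).
- [DF] S. Dutta, T. Faulkner, *A canonical purification for the entanglement wedge cross-section*, arXiv:1905.00577.
- [DL] S. Doplicher, R. Longo, *Standard and split inclusions of von Neumann algebras*, Invent. Math. 75 (1984).
- [DR] N. Datta, R. Renner, *Smooth entropies and the quantum information spectrum*, IEEE Trans. Inform. Theory 55 (2009).
- [FH] C. Fewster, S. Hollands, *Quantum energy inequalities in two-dimensional conformal field theory*, Rev. Math. Phys. 17 (2005).
- [GK] I. Gohberg, M. Krein, *Theory and Applications of Volterra Operators in Hilbert Space*, AMS, 1970.
- [HS] S. Hollands, K. Sanders, *Entanglement Measures and Their Properties in Quantum Field Theory*, Springer, 2018.
- [HT] A. Henriques, J. Tener, *A genus zero functorial CFT associated to the vacuum sector of a conformal net*, arXiv:2608.24437.
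- [LX] R. Longo, F. Xu, *Von Neumann entropy in QFT*, arXiv:1911.09390.
- [PW] L. Panebianco, B. Wegener, *Modular nuclearity and entanglement measures*, arXiv:2110.05823; see also arXiv:2108.09074.
- [R] G. Raggio, *Comparison of Uhlmann's transition probability with the one induced by the natural cone of von Neumann algebras in standard form*, Lett. Math. Phys. 6 (1982).
- [X18] F. Xu, *Some results on relative entropy in quantum field theory*, arXiv preprint, October 2018.
- [X26] F. Xu, *Mutual information and the global index for conformal nets*, arXiv:2612.01718.
- [Z] Y. Zhu, *Modular invariance of characters of vertex operator algebras*, J. Amer. Math. Soc. 9 (1996).
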